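\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\mm}{\mathbf m}
\newcommand{\cc}{\mathsf c}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\curl}{\operatorname{curl}}

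\begin{document}
\title[Impulsive gravitational waves]{The interaction of arbitrarily many impulsive gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the Einstein vacuum equations in which any finite number of impulsive gravitational waves of small amplitude collide and pass through one another. No symmetry is assumed. The spacetime is built one cell at a time, in a regularity class just above $H^2$. The main step is to show that a wave front which crosses such cells, and the other fronts, carries an amplitude of class better than $H^1$. For this we adapt the analysis of rough null hypersurfaces due to Klainerman and Rodnianski.
\end{abstract}
\maketitle

\section{Introduction}

An impulsive gravitational wave is a solution of the Einstein vacuum equations
\begin{equation}\label{EVE}
\Ric(g)=0
\end{equation}
whose metric is continuous and whose curvature has a Dirac mass on a null hypersurface, the \emph{front}. In this paper we solve the local existence problem for the collision of $N$ such waves, for every $N$ and without symmetry. These metrics do not belong to $H^{3/2}$, so the general local theory \cite{KR1,ST,KRS} does not apply to them.

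Fix unit vectors $\omega_1,\dots,\omega_N\in\R^3$, with $\omega_i\ne\pm\omega_j$ for $i\neq j$, and numbers $|t_i|<1$. Set
$$u^0_i=t-t_i-\omega_i\cdot x,\qquad \Pi_i=\{t=0,\ u_i^0=0\}.$$
Let $B$ be the closed unit ball in $\{t=0\}$. We assume that the waves have not yet met, that is, the discs $\Pi_i\cap B$ are disjoint. We call $(h,k)$ \emph{impulsive data of size $\ep$} on $B$ if the following hold.
\begin{itemize}
\item On each of the $N+1$ pieces of $B$ the pair $(h,k)$ is smooth up to the boundary, solves the vacuum constraints, and is $\ep$-close to the flat data in $C^7$.
\item The metric $h$ is continuous. If $\nu$ is the $h$-unit normal of $\Pi_i$ close to $\omega_i$, the jumps across $\Pi_i$ obey\footnote{In Gaussian coordinates about $\Pi_i$, the shear of one null normal jumps, while the other shear and both expansions are continuous. Jumps are always taken from $u_i<0$ to $u_i>0$.}
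\begin{equation}\label{datajump}
[\pr_\nu h]=2[k],\qquad [k](\nu,\cdot)=0,\qquad \tr_h[k]=0.
\end{equation}
\end{itemize}

\begin{theorem}[Main Theorem]\label{main}
Let $\kappa>0$ and $\CC=\{t\ge0,\ |x|+(1+\kappa)t<1\}$. There exist $\ep_0>0$, $\si>0$ and $p>2$ such that all impulsive data of size $\ep\le\ep_0$ are induced by a continuous Lorentz metric $g$ on $\CC$, with $\|\pr g\|_{L^p_tL^\infty_x}\les\ep$, which solves \eqref{EVE} in the sense of distributions. Moreover:
\begin{enumerate}
\item From each $\Pi_i$ issues a null hypersurface $\NN_i=\{t=f_i(x)\}$, which is $O(\ep)$-close to $\{u_i^0=0\}$ in $C^{1,1/3}$.
\item In each of the regions into which the $\NN_i$ divide $\CC$, $g$ is the restriction of a metric $g'$ with
$$\|g'-\mm\|_{L^\infty_tH^{2+\si}_x}+\|\pr_tg'\|_{L^\infty_tH_x^{1+\si}}\les\ep,$$
where $\mm$ is the Minkowski metric.
\item Across $\NN_i$ we have $[\pr g]=n_i\otimes a_i$, where $n_i=dt-df_i$ and $a_i$ is H\"older continuous. Up to a term in $L^\infty_tH^\si_x$, the curvature $R_{\alpha\beta\mu\nu}$ equals
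\begin{equation}\label{curv}
\frac12\sum_{i=1}^N\big(n_\beta n_\mu a_{\alpha\nu}+n_\alpha n_\nu a_{\beta\mu}-n_\alpha n_\mu a_{\beta\nu}-n_\beta n_\nu a_{\alpha\mu}\big)_i\,\de(t-f_i).
\end{equation}
The $i$-th coefficient vanishes nowhere on the generators of $\NN_i$ which start at points where $[k]\ne0$.
\end{enumerate}
\end{theorem}

Thus every wave survives all the collisions, and no new impulsive wave is created. Any number of fronts may pass through the same point.

\begin{remark}[Plane waves]
Let $A_i$ be symmetric trace free tensors on $\omega_i^\perp$, and suppose that the caps $B\cap\{u_i^0\ge0\}$ are disjoint. Then the data induced on $B$ by
$$\mm+\sum_i\big(2(u_i^0)_+A_i+(u_i^0)_+^2A_i^2\big)$$
are impulsive data. Near each cap they are the data of Penrose's plane wave \cite{Pe}.

Any finite family of pairwise non-parallel null hyperplanes can be put in this position, with a prescribed compact set inside $\CC$. Indeed, choose a Lorentz frame whose time axis lies in none of the planes spanned by two of the null directions. Then enlarge the compact set so that it meets all the hyperplanes, shrink it by a dilation, place it just below the point $(1,0)$, and take $\kappa$ small. The Main Theorem therefore covers the collision of $N$ weak plane waves with arbitrary directions and polarizations. By scaling, if the hyperplanes have a common point it covers arbitrary amplitudes near that point.
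\end{remark}

Explicit collisions of two plane waves were found by Szekeres \cite{Sz} and Khan--Penrose \cite{KP}. Without symmetry, Luk and Rodnianski treated one wave \cite{LR1} and two waves \cite{LR2}, of arbitrary amplitude. They work in a double null foliation, which can be adapted to at most two fronts. Luk and Van de Moortel \cite{LV} constructed the interaction of three waves of small amplitude in polarized $U(1)$ symmetry. We refer to \cite{HL} for related work. We know of no earlier result for three waves without symmetry, or for four waves meeting transversally at a point. For semilinear equations it is known that triple interactions create new, weaker singularities \cite{RR,MR}, so one should not expect a piecewise smooth solution once $N\ge3$.

Our theorem does not contain that of \cite{LV}, which concerns a different class of data and gives a Lipschitz bound. We prove neither such a bound nor uniqueness, and our exponent $\si$ deteriorates as $N$ grows.

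The key idea of the proof is taken from the work of Klainerman and Rodnianski \cite{KR2} on the null cones of rough Einstein metrics. They showed that the null second fundamental form $\chi$ is essentially as regular as $\pr g$. Its trace obeys the Raychaudhuri equation, which involves only the Ricci curvature, and its trace free part is recovered from the Codazzi equation by Calder\'on--Zygmund theory. The argument survives regularization of the metric, because the Ricci curvature of the regularized metric is a commutator.

We use this as follows. The fronts divide spacetime into cells, and in each cell we solve a characteristic problem with data on its past faces. The data are the trace of the preceding cell together with the amplitude $a$ of the wave, which is transported along the front with $\tr\chi$ as a coefficient. If the preceding cells are of class $H^{2+\si}$, transport equations alone put $a$ only in $H^{\si}$, a full derivative less than the next cell requires. The method of \cite{KR2} restores this derivative, provided that the jumps of $\chi$ caused by the other fronts are first removed from the Codazzi system. Each crossing still replaces $\si$ by a smaller positive number. This loss is harmless, since local existence holds for every exponent above $2$.

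The plan of the paper is as follows.
\begin{itemize}
\item Section \ref{se:prelim} introduces fronts and cells, and states the two results on which the construction rests, the Front Theorem and the Cell Theorem.
\item Section \ref{se:null} derives the equations for a front and its amplitude.
\item Section \ref{se:special} describes the structure of a metric with several fronts, and of its regularizations.
\item The remaining sections contain the proofs, which are outlined in section \ref{se:strategy}.
\end{itemize}
Apart from standard analysis we rely on one result, the local existence theorem of Smith and Tataru, stated below as Theorem \ref{ST}.

\section{Geometric preliminaries}\label{se:prelim}

Implicit constants depend only on $N,\omega_i,t_i,\kappa$, and $\ep$ is small in terms of them. The exponents $0<\si\le\frac14$ and $p>2$ are independent of $\ep$. They will be decreased finitely many times, but never within a bootstrap argument. We work on slabs $[0,T]\times\R^3$ with $1\le T\le N+1$. All objects take their flat values outside a spatial ball, whose radius also increases finitely many times. We write $\Delta_\xi v=v(\cdot+\xi)-v$, and $\varrho_\eta\ge0$ is a standard mollifier at scale $\eta$.

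\subsection{The reduced equations}
Let $\Gamma_{\mu\alpha\beta}=\frac12(\pr_\alpha g_{\mu\beta}+\pr_\beta g_{\mu\alpha}-\pr_\mu g_{\alpha\beta})$, $\Gamma_\mu=g^{\alpha\beta}\Gamma_{\mu\alpha\beta}$ and $\Box_g=g^{\alpha\beta}\pr_\alpha\pr_\beta$. We have the classical identity (see for instance \cite{Li})
\begin{equation}\label{ricci}
2\Ric_{\mu\nu}=-\RR_{\mu\nu}(g)+\pr_\mu\Gamma_\nu+\pr_\nu\Gamma_\mu,\qquad \RR(g)=\Box_gg-Q(g,\pr g),
\end{equation}
where
\begin{equation}\label{Q}
Q_{\mu\nu}=2g^{\alpha\beta}g^{\la\rho}\big(\pr_\la g_{\alpha\mu}\pr_\rho g_{\beta\nu}-\Gamma_{\mu\alpha\la}\Gamma_{\nu\beta\rho}\big)-2\Gamma^\la_{\mu\nu}\Gamma_\la .
\end{equation}
It holds in the sense of distributions for $g\in C^0\cap H^1_{loc}$. We shall solve the reduced equations $\RR(g)=0$, and verify $\Gamma_\mu=0$ only at the end.

As in \cite{CB}, we prescribe on $B$ the values $g=-dt^2+h$ and $\pr_tg=-2k$ for the spatial components, and determine $\pr_tg_{0\mu}$ from $\Gamma_\mu=0$. By \eqref{datajump}, the jump of $\pr g$ across $\Pi_i$ is $n_i\otimes(-2[k])$, where $n_i=dt-\nu^\flat$. Indeed, such a jump has the required spatial components and leaves $\Gamma_\mu$ unchanged.

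We extend these data to $\R^3$, ignoring the constraints, in the form
\begin{equation}\label{data}
(g,\pr_tg)|_{t=0}=(\gamma_0,\pi_0)+\sum_{i\in I}1_{\{u_i^0>0\}}(\gamma_i,\pi_i),\qquad I=\{1,\dots,N\}.
\end{equation}
Here $(\gamma_0-\mm,\pi_0)$ and $(\gamma_i,\pi_i)$ are smooth, compactly supported and $O(\ep)$ in $C^4$. The pair $(\gamma_i,\pi_i)$ vanishes near $\Pi_j$ for $j\ne i$. On all of $\Pi_i$ we have $\gamma_i=0$ and $(\pi_i,\pr_x\gamma_i)=n_i\otimes\pi_i$, where $n_i=dt-\vartheta_i\,\omega_i\cdot dx$ is null for $\gamma_0$ and $\vartheta_i=\vartheta_i(\gamma_0)\approx1$.

To obtain \eqref{data} on $B$, cut off near the $i$-th disc the difference of smooth extensions of the data from its two sides. By Taylor's formula $\gamma_i=u_i^0\vartheta_i\pi_i+(u_i^0)^2b_i$ on $B$, and it suffices to extend $\gamma_0,\pi_0,\pi_i,b_i$.

\begin{theorem}[Smith--Tataru \cite{ST}]\label{ST}
Let $0<\si\le\frac14$ and $T>0$. Consider data at some time $t_*\in[0,T]$ for which $e=\|(g-\mm,\pr_tg)(t_*)\|_{H^{2+\si}\times H^{1+\si}}$ is sufficiently small. Then $\RR(g)=0$ has a solution on $[0,T]\times\R^3$ with these data, and
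$$\|(g-\mm,\pr_tg)\|_{C_t(H^{2+\si}\times H^{1+\si})}+\|\pr g\|_{L^2_tC_x^{\si/2}}\les e.$$
\end{theorem}

This is the small data form\footnote{We use the theorem for a system with scalar principal part; see also the introduction of \cite{AIT}. The bound linear in $e$, and hence existence up to time $T$, follow by Duhamel's formula from the linear energy and Strichartz estimates which are part of the theorem in \cite{ST}.} of the main theorem of \cite{ST}. Unlike the result of \cite{KR1}, it does not require the constraints. By a linear change of coordinates, $\mm$ may be replaced by $\mm+\vartheta\,dt^2$ for small $\vartheta$.

By interpolation $\|\pr g\|_{L^p_tC_x^{\si/4}}\les e$ for some $p>2$. Also $\|g-\mm\|_{C^{1/2}_{t,x}}\les e$, and by the equation $\|\pr_t^2g\|_{C_tH^\si}\les e$. Differentiating the equation, and using
$$\|v\,\pr_xw\|_{H^\si}\les\|v\|_{L^\infty}\|w\|_{H^{1+\si}}+\|w\|_{L^\infty}\|v\|_{H^{1+\si}}$$
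together with the Sobolev product estimates for the cubic terms, we get
\begin{equation}\label{source}
\|\Box_g\pr g\|_{L^2_tH^\si_x}\les e^2 .
\end{equation}
A solution of $\RR(g)=0$ which obeys all these bounds with $e\les\ep$ will be called a \emph{rough solution}.

\subsection{Fronts}
Rotate the axes so that $\omega_i^3\ne0$ for all $i$, and write $x=(y,x^3)$, $\nabla=\nabla_y$. Then $\{u_i^0=0\}$ is a graph $x^3=\phi_i^0(t,y)$.

\begin{definition}
An \emph{$i$-front} is a graph $\NN_i=\{x^3=\phi_i(t,y)\}$ with $\phi_i=\phi_i^0$ at $t=0$ and $\|\phi_i-\phi_i^0\|_{C^{1,1/3}}\les\ep$. An \emph{$i$-wave} is an $i$-front together with a symmetric tensor $a_i(t,y)$ such that
\begin{equation}\label{wave}
\big\|\big(a_i,\pr(\phi_i-\phi_i^0)\big)\big\|_{(H^{1+\si}\cap C^\si)([0,T]\times\R^2)}\les\ep .
\end{equation}
\end{definition}

We extend $\phi_i$ to all $t$ with the same $C^{1,1/3}$ bound. Then $\NN_i$ is also a graph $t=f_i(x)$, and we set
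$$u_i=\omega_i^3(\phi_i-x^3),\qquad H_i=1_{\{u_i>0\}},\qquad P_i=\{u_i\le0\},\qquad n_i=dt-df_i .$$
Thus $P_i$ is the past side of $\NN_i$. The two parametrizations of $\NN_i$ define the same space $H^{1+\si}$. We extend $a_i$ and $n_i$ off $\NN_i$ as functions independent of $x^3$, except where they are written as functions of $x$.

For distinct $i,j,l$ we have the following transversality properties.

\medskip\noindent{\bf T1)} $\nabla(\phi_i-\phi_j)$ is close to a nonzero constant vector.

\noindent{\bf T2)} $u_i$ increases at a rate $\gtrsim1$ along curves whose velocity is close to $(1,\omega_j)$.

\noindent{\bf T3)} $n_i,n_j,n_l$ are uniformly linearly independent.

\medskip\noindent
The last one holds because three points on a sphere are never collinear.

The indicator function of a Lipschitz epigraph is a multiplier on $H^s$ for $0\le s<\frac12$. So is that of a set which meets every line parallel to a vector of a fixed basis in an interval, with a norm depending only on $s$ and the basis; see \cite{St}.

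We call $F(x)$ \emph{polyhedral} if it is formed by maxima and minima from constants and from functions $f_i$ with distinct indices. Its gradient is H\"older continuous off finitely many Lipschitz surfaces. Hence $\pr F$ is a multiplier on $H^s$ for $0\le s\le\frac14$, and the one dimensional Sobolev inequality gives
\begin{equation}\label{tame}
\|v\,\Delta_\xi\pr F\|_{L^2}\les|\xi|^\si\|v\|_{H^\si}.
\end{equation}

On a Lipschitz graph $t=F(x)$ we put $n=dt-dF$ and $\bp_\alpha=\pr_\alpha-n_\alpha\pr_t$. Thus $\bp_0=0$, and $\bp_1,\bp_2,\bp_3$ differentiate restrictions to the graph with respect to $x$. The graph is \emph{weakly spacelike} if $g^{nn}:=g^{-1}(n,n)\le0$ almost everywhere.

If a metric $G$ has traces $\gamma=G$, $\Psi_\alpha=\pr_\alpha G$ and $\Xi=\pr_t^2G$ on the graph, then
\begin{gather}
\bp\gamma=\Psi-n\Psi_0,\label{jet}\\
\Box_GG=\DD\Psi+\gamma^{nn}\Xi,\qquad \DD\Psi:=\gamma^{\alpha\beta}(\bp_\alpha\Psi_\beta+n_\alpha\bp_\beta\Psi_0).\label{boxtrace}
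\end{gather}
Where the graph is null, the reduced equations therefore impose the constraint
\begin{equation}\label{constraint}
\DD\Psi=Q(\gamma,\Psi).
\end{equation}

\subsection{Solutions with several fronts}
\begin{definition}
Let $I\subset\{1,\dots,N\}$. An \emph{$I$-solution} is a continuous metric $g$ on $[0,T]\times\R^3$ with data \eqref{data}, the sum being taken over this $I$, together with waves $(\NN_i,a_i)_{i\in I}$, such that:

\medskip\noindent{\bf S1)} Each $\NN_i$ is null for $g$, and $[\pr g]=n_i\otimes a_i$ across it.

\smallskip\noindent{\bf S2)} For each $J\subset I$, $g$ agrees with a rough solution $g_J$ on the \emph{cell}
$$C_J=\{0<t<T,\ \ u_i>0\ (i\in J),\ \ u_i<0\ (i\in I\setminus J)\}.$$

\smallskip\noindent{\bf S3)} $C_J=\{F_J<t<T,\ u_i<0\ (i\in I\setminus J)\}$, where $F_J\ge0$ is a polyhedral function, formed with indices in $J$, whose graph is weakly spacelike for $g_J$ in $t\le T$.
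\end{definition}

We can now state the two steps of the construction.

\begin{theorem}[Front Theorem]\label{front}
Let $g$ be an $I$-solution and $j\notin I$. There is a $j$-wave $(\NN,a)$, with $\NN$ null for $g$ and $a=\pi_j$ at $t=0$, which has the following properties.
\begin{enumerate}
\item $\|\nabla^2\phi\|_{L^p_tL_y^\infty}\les\ep$, and $a$ solves the transport equation \eqref{amp} below along the generators.
\item On each face $\NN\cap C_J$ the trace $\Psi=\pr g|_\NN$ is the restriction of a function of size $O(\ep)$ in $H^{1+\si}$. Both $\Psi$ and $\Psi+n\otimes a$ satisfy \eqref{constraint} there.
\end{enumerate}
\end{theorem}

\begin{theorem}[Cell Theorem]\label{cell}
Let $\NN_i$, $i\in I$, be fronts, and let $\Sigma$ be the graph of $F=\max(0,\max_{i\in I}f_i)$. Let $\gamma-\mm$ and $\Psi$ be compactly supported functions on $\R^3$ which satisfy \eqref{jet} and $\|\Psi\|_{H^{1+\si}}\les\ep$. Assume that \eqref{constraint} holds where $0<F\le T+\frac12$, and that
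\begin{equation}\label{almostnull}
|\gamma^{-1}(n_i,n_i)(x)|\les(F-f_i)^{1/3}(x)\qquad\text{for } i\in I,\quad F(x)\le T+\tfrac12 .
\end{equation}
Then there is a rough solution $g$ on $[0,T]\times\R^3$ with $g=\gamma$ and $\pr g=\Psi$ on $\Sigma\cap\{t<T\}$.
\end{theorem}

In both theorems the exponents $\si,p$ of the conclusion depend only on those of the hypothesis.

\section{Null structure equations}\label{se:null}

A $j$-front is null if and only if
\begin{equation}\label{eik}
\pr_t\phi=\mathcal H\big(g(t,y,\phi),\nabla\phi\big),
\end{equation}
where $\mathcal H$ is smooth near the flat values. We denote by $\cc$ any smooth function of $(g,\nabla\phi)$, and set
$$K=\nabla^2\phi,\qquad \Theta=(K,\pr g|_\NN).$$
By \eqref{eik}, all second derivatives of $\phi$ and $f$, and all first derivatives of $\cc$, have the form $\cc\,\Theta$. The generator $L$ normalized by $L(t)=1$ has components of the form $\cc$. In the coordinates $(t,y)$ we write it as $\pr_t+V\cdot\nabla$.

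The following form of the Raychaudhuri and Codazzi equations, in which the gauge term is absorbed into $\tr\chi$, goes back to \cite{KR0} and \cite{ST}. For a symmetric tensor $W$ on $\R^2$ put $(\curl W)_B=\pr_1W_{2B}-\pr_2W_{1B}$.

\begin{proposition}\label{structure}
Let $g\in C^2$ and let $\phi\in C^3$ solve \eqref{eik}. Then $z=-\tr\chi-L^\mu\Gamma_\mu$ satisfies
\begin{gather}
\cA:K=z+\cc_0\cdot\pr g,\qquad \curl K=0,\label{codazzi}\\
Lz=\cc\,\Theta\cdot\Theta-\tfrac12\RR(g)(L,L).\label{ray}
\end{gather}
Here $\cA$ and $\cc_0$ are of the form $\cc$, and the matrix $\cA^{AB}$ is definite.
\end{proposition}

\begin{proof}
Let $e_A=\pr_A+\pr_A\phi\,\pr_3$ and $s_{AB}=g(e_A,e_B)$. Then
$$\chi_{AB}=-g(L,D_{e_A}e_B)=-L_3K_{AB}-L^\mu\Gamma_{\mu\alpha\beta}e_A^\alpha e_B^\beta .$$
This gives \eqref{codazzi} with $\cA=L_3s^{-1}$, and $L_3\approx\omega_j^3\neq0$.

Since $D_LL=\Gamma^0_{\alpha\beta}L^\alpha L^\beta L$, we have $L(L^\mu)=\cc\,\pr g$, and the Raychaudhuri equation reads
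$$L(\tr\chi)=-|\chi|^2+\Gamma^0_{\alpha\beta}L^\alpha L^\beta\tr\chi-\Ric(L,L).$$
By \eqref{ricci}, $\Ric(L,L)=-\frac12\RR(L,L)+L(L^\mu\Gamma_\mu)-L(L^\mu)\Gamma_\mu$. This proves \eqref{ray}.
\end{proof}

Suppose next that $\Psi$ satisfies \eqref{constraint} on $\NN$. Then $\Psi+n\otimes a$ does so if and only if
\begin{equation}\label{amp}
2n^\alpha\bp_\alpha a+(g^{\alpha\beta}\bp_\alpha n_\beta)\,a=Q(g,\Psi+n\otimes a)-Q(g,\Psi).
\end{equation}
Since $n^\alpha=n^0L^\alpha$ with $n^0\approx-1$, this is an equation of the form
\begin{equation}\label{amp2}
La=\cc\,\Theta\cdot a+\cc\,a\cdot a .
\end{equation}
The corresponding jump of $\Gamma_\mu$ is $b_\mu=a_{\mu\alpha}n^\alpha-\frac12(\tr a)n_\mu$.

\begin{lemma}\label{polar}
Let $(\NN,a)$ be as in the Front Theorem. Almost everywhere on the set where $\Gamma_\mu(g,\Psi)=0$, we have $|Lb|\les(|\Theta|+|a|)|b|$.
\end{lemma}

\begin{proof}
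The functions $g,n,a$ are in $H^1\cap L^\infty$ on $\NN$, so we may use the chain rule. Let $\hat\Gamma_{\mu\alpha\beta}$ be the Christoffel symbols formed with $\Psi+\frac12n\otimes a$. Let $\hat D$ be the corresponding covariant derivative in the tangential direction $n^\alpha$. Then $\hat Dg=0$. Differentiating $g^{nn}=0$ tangentially, and using $\bp_\alpha n_\beta=\bp_\beta n_\alpha$, we see that $\hat Dn$ is a multiple of $n$.

The jump of a quadratic form is twice its polarization, evaluated on the mean value and the jump. Hence the first term of \eqref{Q} contributes to the right side of \eqref{amp} the expression
$$2n^\la\hat\Gamma^\alpha_{\la\mu}a_{\alpha\nu}+2n^\la\hat\Gamma^\alpha_{\la\nu}a_{\alpha\mu}+n_\mu W_\nu+n_\nu W_\mu,\qquad W_\mu=\hat\Gamma_{\mu\alpha\beta}a^{\alpha\beta}.$$
The last term of \eqref{Q} contributes $O((|\Theta|+|a|)|b|)$, because $\Gamma_\mu(g,\Psi)=0$. Up to this error, $2\hat Da$ is therefore a scalar multiple of $a$ plus $n\otimes W+W\otimes n$. The map $a\mapsto b$ annihilates the latter tensor, since $n$ is null, and the lemma follows.
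\end{proof}

\section{Special structure of a metric with several fronts}\label{se:special}

In this section $g$ is an $I$-solution. The singular part of $\Box_gg$ on $\NN_i$ is proportional to $g^{-1}(n_i,n_i)=0$. Hence $\RR(g)=0$ in the sense of distributions.

\begin{proposition}\label{additive}
There is a function $M(t)\ge\ep$ with $\|M\|_{L^p}\les\ep$ such that
\begin{equation}\label{decomp}
\pr g=\tilde\Psi+\sum_{i\in I}H_i\,n_i\otimes a_i,\qquad \|\tilde\Psi(t)\|_{C^\si(\R^3)}\le M(t).
\end{equation}
Moreover $\|g-\mm\|_{C^{1/2}_{t,x}}\les\ep$, and for all $t$ the function $\pr g(t)$ is $O(\ep)$ in $L^4$ on uniformly Lipschitz graphs in $\R^3$.
\end{proposition}

\begin{proof}
On $C_J$ we have $\tilde\Psi=\pr g_J-\sum_{i\in J}n_i\otimes a_i$, a function in $L^p_tC^\si_x$. By {\bf S1)}, for almost every $t$, $\tilde\Psi(t)$ is continuous off the curves in which two fronts meet. Almost every segment avoids these curves.

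Consider a continuous function on a segment which agrees at each point with one of $2^N$ H\"older functions. Its H\"older seminorm is at most the sum of theirs, as one sees by passing repeatedly to the last point at which it agrees with the current one. This proves \eqref{decomp}, and in the same way the bound for $g$. The last assertion follows from $|\pr g|\le\sum_J|\pr g_J|$ and the trace theorem for $H^1(\R^3)$.
\end{proof}

It is essential that no products $H_iH_j$ occur in \eqref{decomp}. Singular integrals of such products are unbounded.

Let $g_\eta=\varrho_\eta*g$ be the mollification in $x$. Since $\pr g\in C_tL^2_x$, the equation shows that $g_\eta\in C^2_tC^\infty_x$.

\begin{proposition}\label{defect}
Let $d$ be the distance to the fronts at fixed time. Then
$$|\RR(g_\eta)|\les M^2\big(\eta^\si+1_{\{d\le\eta\}}\big),\qquad |\pr_x\RR(g_\eta)|\les M^2\eta^{-1}.$$
\end{proposition}

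\begin{proof}
Write the equation as $\pr_t^2g=B^{k\beta}(g)\pr_k\pr_\beta g+\hat Q(g,\pr g)$, with $k=1,2,3$. Then $\RR(g_\eta)/g_\eta^{00}$ equals
$$\int\frac{\pr}{\pr x'^k}\Big\{\varrho_\eta(x-x')\big[B^{k\beta}(g_\eta(x))-B^{k\beta}(g(x'))\big]\Big\}\pr_\beta g(x')\,dx'+\varrho_\eta*\hat Q-\hat Q(g_\eta,\pr g_\eta).$$
The kernel in the integral has mean zero and $L^1$ norm $O(M)$. Its $x$-derivatives have $L^1$ norm $O(M/\eta)$. The whole expression is therefore bounded by $M\operatorname{osc}\pr g+M^2\operatorname{osc}g$, where the oscillations are taken over the ball of radius $\eta$ about $x$. Its derivatives are $O(M^2/\eta)$. Now apply Proposition \ref{additive}.
\end{proof}

\section{Strategy of the proof}\label{se:strategy}

\begin{enumerate}
\item {\sl Section \ref{se:basic}.} We prove energy estimates between weakly spacelike graphs, a trace lemma for rough solutions, and elliptic estimates for the system \eqref{codazzi}.
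\item {\sl Section \ref{se:front}.} We prove the Front Theorem.
\begin{itemize}
\item A bootstrap argument in H\"older spaces shows that the fronts of the metrics $g_\eta$ have no caustics, with bounds uniform in $\eta$.
\item On the limiting front the trace lemma applies. A second use of \eqref{codazzi} and \eqref{ray} then gives the $H^{1+\si}$ estimates.
\end{itemize}
\item {\sl Section \ref{se:cell}.} We prove the Cell Theorem by approximating $\Sigma$ with smooth spacelike hypersurfaces. The region above $\Sigma$ lies in the past domain of dependence of its last time slice. We can therefore obtain Strichartz estimates there by applying Theorem \ref{ST} backwards in time.
\item {\sl Section \ref{se:main}.} We assemble the cells by induction on the set of waves, and propagate the gauge condition.
\end{enumerate}

\section{Basic estimates}\label{se:basic}

\subsection{Energy estimates}
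Let $g$ be uniformly close to $\mm$, with $\|\pr g\|_{L^2_tL^\infty_x}\le1$. For $0\le s\le1$ the Cauchy problem for $\Box_g$ is well posed in $H^{1+s}\times H^s$, with sources in $L^2_tH^s_x$.

Let $\EE$ be the space of $v$ with $(v,\pr_tv)\in C_t(H^1\times L^2)$ and $\Box_gv\in L^2_{t,x}$. By Friedrichs' lemma, applied to $\Box_g/g^{00}$, the spatial mollifications of $v\in\EE$ lie in $H^2_{t,x}$ and converge to $v$ in $\EE$. The quantities below are defined on $\EE$ by this density.

\begin{lemma}\label{energy}
Let $0\le F_1\le F_2\le T$ have weakly spacelike Lipschitz graphs, and let $\Omega=\{F_1<t<F_2\}$. For $F=F_1,F_2$ set
$$E_F(v)=\int_{\{F_1<F_2\}}\big(|\bp v|^2+|g^{nn}||\pr_tv|^2+|v|^2\big)(F(x),x)\,dx .$$
Then, for $v\in\EE$,
$$E_{F_2}(v)\les E_{F_1}(v)+\|\Box_gv\|_{L^2(\Omega)}^2,$$
and the same holds with $F_1$ and $F_2$ exchanged. If one of the two energies vanishes, and $|\Box_gv|\le b(t)(|v|+|\pr v|)$ in $\Omega$ with $b\in L^1$, then $v=0$ in $\Omega$.
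\end{lemma}

\begin{proof}
The current $P^\alpha=\pr_tv\,\pr^\alpha v-\frac12\de_0^\alpha(\pr^\mu v\,\pr_\mu v+v^2)$ satisfies
$$-2n_\alpha P^\alpha=g^{\alpha\beta}\bp_\alpha v\,\bp_\beta v-g^{nn}(\pr_tv)^2+v^2,$$
and $|\pr_\alpha P^\alpha|\les(|\Box_gv|+|v|+|\pr g||\pr v|)|\pr v|$. Integrate over $\Omega\cap\{t<t'\}$, or over $\Omega\cap\{t>t'\}$, and apply Gronwall's inequality in $t'$.
\end{proof}

\begin{lemma}[Trace Lemma]\label{trace}
Let $g$ be a rough solution, and let $0\le F\le T$ be a polyhedral function with weakly spacelike graph. Then the trace $\Psi$ of $\pr g$ satisfies $\|\Psi\|_{H^{1+\si/4}(\R^3)}\les\ep$, and \eqref{constraint} holds where the graph is null.
\end{lemma}

\begin{proof}
Consider the linear map which sends the Cauchy data of $v$ and the source $\Box_gv$ to $\bp v$ on the graph. By Lemma \ref{energy} it maps $H^1\times L^2\times L^2_tL^2_x$ to $L^2$. It also maps $H^2\times H^1\times L^2_tH^1_x$ to $H^{1/4}$, since in that case $\pr v\in H^1_{t,x}$ has a trace in $H^{1/2}$, and $\pr F$ is a multiplier on $H^{1/4}$. Interpolate, and take $v=\pr g$, using \eqref{source}.

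On the null part of the graph, \eqref{boxtrace} gives $\Box_gg_\eta=\DD(\pr g_\eta)$, where $\DD$ is formed with $g$. We have $\pr g_\eta\to\pr g$ in $\EE$, and consequently $\Box_gg_\eta\to Q(g,\pr g)$ in $H^1_{t,x}$. Thus both sides converge in $L^2$ on the graph.
\end{proof}

\subsection{Elliptic estimates}
Here all tensors are supported in a fixed disc of $\R^2$, and $C^{\si-1}=B^{\si-1}_{\infty,\infty}$.

\begin{lemma}\label{hodge}
Let $1<q<\infty$, and let $\cA$ be sufficiently close in $C^{1/2}$ to a constant definite matrix. Then, for symmetric $W$ in $L^q$ or in $C^\si$ respectively,
\begin{align*}
\|W\|_{L^q}&\les\|\cA:W\|_{L^q}+\|\curl W\|_{W^{-1,q}},\\
\|W\|_{C^\si}&\les\|\cA:W\|_{C^\si}+\|\curl W\|_{C^{\si-1}}.
\end{align*}
\end{lemma}

\begin{proof}
By perturbation we may assume that $\cA$ is constant. The kernel of the symbol of $\curl$ is spanned by $\xi\otimes\xi$, and $\cA(\xi,\xi)\ne0$, so the system is elliptic. Calder\'on--Zygmund theory gives both estimates with an additional term $\|W\|_{H^{-2}}$. This term is removed by compactness, since the homogeneous system has no nonzero compactly supported solution.
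\end{proof}

The next lemma is a form of the cancellation known from the theory of vortex patches \cite{BC}.

\begin{lemma}\label{patch}
Assume that $\|\nabla\ell\|_{C^\si}\les1$ and $|\nabla\ell|\gtrsim1$. Let $H=1_{\{\ell>0\}}$ and $\Lambda=b\,\nabla\ell\otimes\nabla\ell$. Then $\|\curl(H\Lambda)\|_{C^{\si-1}}\les\|b\|_{C^\si}$. If in addition $\Lambda\in H^1$, then $\curl(H\Lambda)=H\curl\Lambda$.
\end{lemma}

\begin{proof}
The second statement holds because $\nabla H$ is parallel to $\nabla\ell$. For the first, fix $y_0$, let $\ell^0$ be the linearization of $\ell$ at $y_0$, and put $W^0=1_{\{\ell^0>0\}}\Lambda(y_0)$. Then $\curl W^0=0$. In the disc of radius $r$ about $y_0$, the signs of $\ell$ and $\ell^0$ differ only in a strip of width $O(r^{1+\si})$. Hence the mean of $|H\Lambda-W^0|$ over this disc is $O(r^\si\|b\|_{C^\si})$. It follows that the Littlewood--Paley piece of $\curl(H\Lambda)$ at frequency $\la$ is $O(\la^{1-\si}\|b\|_{C^\si})$ at $y_0$.
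\end{proof}

\section{Proof of the Front Theorem}\label{se:front}

\subsection{Bootstrap assumptions}
Fix $\si,p$ for which the results of section \ref{se:special} hold and $\si\le1-2/p$. Put $\si_1=\si/2$.

Let $\phi$ be the solution of \eqref{eik} for the metric $g_\eta$, with $\phi=\phi_j^0$ at $t=0$. By the method of characteristics it exists, and is of class $C^3$, as long as $\nabla\phi$ stays near its flat value and $K\in L^1_tL_y^\infty$. The data \eqref{data} are smooth near $\Pi_j$, because $j\notin I$. Hence $\|z(0)\|_{C^2}\les\ep$ for small $\eta$. We assume that, on an interval $[0,t_*]$,

\medskip\noindent{\bf B1)} $\|\nabla(\phi-\phi_j^0)\|_{L^\infty_tC_y^{1/2}}\le\ep^{2/3}$,\qquad
{\bf B2)} $\|z\|_{L^\infty_tC_y^{\si_1}}\le\ep^{2/3}$.

\medskip\noindent
By \eqref{codazzi}, Proposition \ref{additive} and Lemma \ref{hodge},
\begin{equation}\label{L4}
\|\Theta\|_{L^\infty_tL^4_y}\les\ep+\|z\|_{L^\infty}.
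\end{equation}

For $i\in I$ and $\xi=(\xi',\xi^3)\in\R^3$ put $\ell_{i,\xi}=u_i(t,y-\xi',\phi-\xi^3)$ and $H_{i,\xi}=1_{\{\ell_{i,\xi}>0\}}$. Define $\Lambda_{i,\xi}=(\Lambda^K_{i,\xi},\Lambda^g_{i,\xi})$ by
$$\Lambda^g_{i,\xi}=(n_i\otimes a_i)(t,y-\xi'),\qquad
\Lambda^K_{i,\xi}=\frac{\cc_0\cdot\Lambda^g_{i,\xi}}{\cA(\nabla\ell_{i,\xi},\nabla\ell_{i,\xi})}\,\nabla\ell_{i,\xi}\otimes\nabla\ell_{i,\xi}.$$
By {\bf T1)}, these are $O(\ep)$ in $C^\si_y$. We remove the jumps from $\Theta$ by writing
\begin{equation}\label{renorm}
\Theta=\tilde\Theta+\sum_{i\in I}\int\varrho_\eta(\xi)H_{i,\xi}\Lambda_{i,\xi}\,d\xi .
\end{equation}
By \eqref{decomp}, $\tilde\Theta=(\tilde K,\varrho_\eta*\tilde\Psi)$. By \eqref{codazzi} and Lemma \ref{patch},
$$\cA:\tilde K=z+\cc_0\cdot(\varrho_\eta*\tilde\Psi),\qquad \|\curl\tilde K\|_{C^{\si-1}}\les\ep .$$
For fixed $\eta$ the integrals in \eqref{renorm} belong to $C^\si_y$, so Lemma \ref{hodge} applies to $\tilde K$. We obtain
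\begin{equation}\label{holder}
\|\tilde\Theta(t)\|_{C^{\si_1}}+\|\Theta(t)\|_{L^\infty}\les M'(t):=M(t)+\|z\|_{L^\infty_tC_y^{\si_1}} .
\end{equation}

Since $\nabla V=\cc\,\Theta$, the flow $X_t$ of $V$ has $\nabla X_t$ uniformly close to the identity. Consider the generators starting at $\theta$ and $\theta'$, and let $r=|\theta-\theta'|\le1$. By {\bf T2)}, they lie on opposite sides of $\{\ell_{i,\xi}=0\}$ only during a time $O(r)$. Hence
\begin{equation}\label{twogen}
\int_0^{t_*}M'\,|\Theta(t,X_t\theta)-\Theta(t,X_t\theta')|\,dt\les\|M'\|_{L^p}^2\,r^{\si_1}.
\end{equation}
It follows that the quadratic term in \eqref{ray} contributes $O(\ep^{4/3})$ to the $C^{\si_1}$ norm of $z$.

Next we integrate $\RR(g_\eta)(L,L)$ along the generators. By Proposition \ref{defect} and {\bf T2)}, the integral is $O(\ep^2(\eta^\si+\eta^{1-2/p}))=O(\ep^2\eta^\si)$ in $L^\infty$, and $O(\ep^2\eta^{-1/2})$ in $C^{1/2}_\theta$. By interpolation it is $O(\ep^2\eta^{\si/4})$ in $C^{\si_1}_\theta$.

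We conclude that $\|z\|_{L^\infty_tC^{\si_1}_y}\les\ep$. This improves {\bf B2)}, and by \eqref{L4} and Morrey's inequality it improves {\bf B1)}. Therefore $\phi$ exists on $[0,T]$, and all the estimates above hold with $M$ in place of $M'$.

\subsection{The limiting front}
The function $\phi-\phi_j^0$ is $O(\ep)$ in $L^\infty_tC_y^{1,1/2}$, and its time derivative is $O(\ep)$. By interpolation and \eqref{eik}, it is $O(\ep)$ in $C^{1,1/3}_{t,y}$. Also $|Lz|\les M^2$. Along a sequence $\eta\to0$ we thus have convergence of $\phi$ in $C^1$, and uniform convergence of $z$.

The limit of $\phi$ defines a $j$-front $\NN$ which is null for $g$. By \eqref{decomp} and dominated convergence, the restrictions of $\pr g_\eta$ converge to $\pr g|_\NN$ in $L^2_{t,y}$. By Lemma \ref{hodge}, $K$ converges in $L^2_{t,y}$ as well. Hence \eqref{ray} holds in the limit, without its last term, and so do \eqref{L4}--\eqref{twogen}, with $\varrho_\eta$ replaced by the Dirac mass. We write $\ell_i,H_i,\Lambda_i$ for the quantities with $\xi=0$.

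Define $a$ by solving \eqref{amp2} along the generators, with $a=\pi_j$ at $t=0$. By Gronwall's inequality,
\begin{equation}\label{persist}
|a(t,X_t\theta)-\pi_j(\theta)|\les\ep|\pi_j(\theta)|.
\end{equation}
We rename $\si_1$ as $\si$. Since $M\ge\ep$, the inequality \eqref{twogen} and Gronwall's inequality show that $a$ is $O(\ep)$ in $C^\si_{t,y}$. The same argument, applied to $\pr_t\nabla X=\cc\,\Theta\,\nabla X$, shows that $\nabla X$ is bounded in $C^\si_{t,\theta}$.

From now on we count $a$ among the components of $\Theta$ and $\tilde\Theta$, and we set $Z=(z,a)$. The equations become
\begin{gather}
LZ=\cc\,\Theta\cdot\Theta,\qquad \Theta=\tilde\Theta+\sum_iH_i\Lambda_i,\label{sys1}\\
\cA:\tilde K=z+\cc_0\cdot\tilde\Psi,\qquad \curl\tilde K=-\sum_i\curl(H_i\Lambda_i^K).\label{sys2}
\end{gather}

Fix $J\subset I$. By {\bf S1)}--{\bf S3)}, the graph of
\begin{equation}\label{lid}
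\min\Big(T,\ \max\big(F_J,\ \min_{l\in(I\setminus J)\cup\{j\}}f_l\big)\Big)
\end{equation}
is weakly spacelike for $g_J$ and contains the face $\NN\cap C_J$. By the Trace Lemma, $\pr g$ is the restriction to this face of an $H^{1+\si}$ function, and it satisfies \eqref{constraint} there.

For almost every $t$, the function $\tilde\Psi|_\NN$ is thus piecewise in $H^{1+\si}_y$, and it is continuous across the curves $\{\ell_i=0\}$. Its gradient therefore has no singular part. Also
$$\nabla\Lambda_i=O(1)\,\nabla a_i+O(1)\,a_i\cdot(\Theta,\nabla\pr\phi_i),$$
with H\"older continuous coefficients. Using \eqref{wave} for the waves $i\in I$, we find a function $M_1\ge M$ such that
\begin{equation}\label{M1}
\|\nabla(\tilde\Psi|_\NN)(t)\|_{H^\si}+\sum_i\|\nabla\Lambda_i(t)\|_{H^\si}\le M_1(t),\qquad\|M_1\|_{L^2}\les\ep .
\end{equation}
In particular $\curl(H_i\Lambda_i^K)=H_i\curl\Lambda_i^K$, by Lemma \ref{patch}.

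It remains to prove \eqref{wave} for $(\NN,a)$. Once this is done, \eqref{amp} shows that $\Psi+n\otimes a$ satisfies \eqref{constraint}.

\subsection{Estimates for $\nabla Z$}
Fix $0<r\le1$ and set
$$[v]_q=r\|v\|_{L^q}+\sup_{|\xi|\le r}\|\Delta_\xi v\|_{L^q(\R^2)}.$$
This is equivalent to the $K$-functional of the pair $(L^q,W^{1,q})$. It therefore changes by a bounded factor under composition with $X_t^{\pm1}$. Choose $q\in(2,\min(p,4)]$ such that $H^\si\subset L^q$.

Apply Lemma \ref{hodge} to $\Delta_\xi\tilde K$. By \eqref{L4}, differences of the coefficients are $O(r)$ in $L^q$. With \eqref{sys2} and \eqref{M1} this gives
$$[\tilde\Theta(t)]_q\les[Z(t)]_q+rM_1(t).$$

Next integrate \eqref{sys1} along the generators, and take differences in $\theta$. The differences of $H_i$ contribute at most a multiple of
$$\ep\int_0^TM(s)\,1_{\{|\ell_i(s,X_s\theta)|\le Cr\}}\,ds .$$
By {\bf T1)} and {\bf T2)}, this indicator function has integral $O(r)$ in $s$, and also in $\theta$ over a fixed disc. By Schur's test the contribution is $O(\ep r\|M\|_{L^q})$ in $L^q_\theta$. Therefore
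$$[Z(t)]_q\les\ep r+\int_0^tM\big([\tilde\Theta]_q+rM_1\big)\,ds .$$
Gronwall's inequality gives $[Z(t)]_q\les\ep r$. Since $r$ is arbitrary,
\begin{equation}\label{W1q}
\|\nabla Z(t)\|_{L^q}\les\ep,\qquad\|\nabla\tilde\Theta(t)\|_{L^q}\les M_1(t).
\end{equation}

\subsection{Fractional estimates for $\nabla Z$}
We may now differentiate. Let $\tau_i(\theta)$ be the time at which the generator starting at $\theta$ crosses $\NN_i$. Where $\tau_i$ is defined, its gradient is H\"older continuous. We have
\begin{equation}\label{gradZ}
\nabla_\theta\big(Z(t,X_t\theta)\big)=\nabla Z(0,\theta)+\int_0^t\mathcal G(s,X_s\theta)\,\nabla X_s\,ds+\sum_i\mathcal B_i(t,\theta),
\end{equation}
where, schematically,
\begin{align*}
\mathcal G&=\cc\,\Theta^3+\cc\,\Theta\cdot\Big(\nabla\tilde\Theta+\sum_iH_i\nabla\Lambda_i\Big),\\
\mathcal B_i&=1_{\{0<\tau_i<t\}}\,\cc\,\Lambda_i\cdot\Big(2\tilde\Theta+\Lambda_i+2\sum_{l\ne i}H_l\Lambda_l\Big)\nabla\tau_i .
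\end{align*}
The terms of $\mathcal B_i$ are evaluated at the crossing point. The formula is justified by mollifying $\cc,\tilde\Theta,\Lambda_i$ in $y$.

We first estimate $\mathcal B_i$. The function $\nabla\phi$ is H\"older continuous in $t$, while $\pr g|_\NN$, $a$ and $H_i\Lambda_i$ are $O(\ep)$ in $H^\si_{t,y}$. Hence the increments of $\tilde\Theta$ over a time $r$ are $O(\ep r^\si)$ in $L^2_tH^{-2}_y$. We interpolate with the bound in $L^2_tC^\si_y$ and decrease $\si$. The increments of $\tilde\Theta$ over a distance $r$, in $t$ or in $y$, are then $O(\ep r^\si)$ in $L^2_tL_y^\infty$.

By {\bf T1)}, the edge $\{\ell_i=0\}$ is a Lipschitz graph over the plane of $t$ and of one direction in $y$. It follows that the restriction of $\tilde\Theta$ to the edge is $O(\ep)$ in $H^\si$, after a further decrease of $\si$. This remains true in the bi-Lipschitz parameter $\theta$. The other factors of $\mathcal B_i$ are either H\"older continuous or, by {\bf T1)} and {\bf T3)}, indicators of Lipschitz epigraphs. Thus $[\mathcal B_i]_2\les\ep r^\si$.

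By \eqref{holder}, for every finite $m$ the differences of $\cc$, $H_i$ and $\Theta/M$ are bounded in $L^m_{loc}$ by a positive power of $r$. We combine this, through H\"older's inequality, with \eqref{L4}, \eqref{M1} and \eqref{W1q}, using that $q>2$. For a smaller $\si$,
$$[\mathcal G]_2\les M[\nabla\tilde\Theta]_2+MM_1r^\si .$$
Differentiating \eqref{sys2} gives
$$\cA:\pr_B\tilde K=\pr_Bz+\cc_0\cdot\pr_B(\tilde\Psi|_\NN)+\cc\,\Theta\cdot\tilde\Theta .$$
Moreover $\|\curl\Delta_\xi\pr_B\tilde K\|_{H^{-1}}\les[\curl\tilde K]_2\les M_1r^\si$ for $|\xi|\le r$. Lemma \ref{hodge}, applied to $\Delta_\xi\pr_B\tilde K$, then yields in the same way
$$[\nabla\tilde\Theta]_2\les[\nabla Z]_2+M_1r^\si .$$
Since $\nabla X$ is H\"older continuous, \eqref{gradZ} now implies
$$[\nabla Z(t)]_2\les\ep r^\si+\int_0^tM[\nabla Z]_2\,ds .$$
By Gronwall's inequality, and after decreasing $\si$, $\|a\|_{L^\infty_tH^{1+\si}_y}\les\ep$.

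Finally we recover the regularity in $t$. Let $v$ be $a$ or $\nabla(\phi-\phi_j^0)$. Then $v\in L^2_tH^{1+\si}_y$ and $\pr_tv\in L^2_{t,y}$, with norms $O(\ep)$. By Fourier interpolation, $\nabla v$ is $O(\ep)$ in $H^{\si/2}_{t,y}$. The same is then true of $\Theta$, of $\pr_ta=-V\cdot\nabla a+\cc\,\Theta\cdot a$, and of $\pr\pr_t\phi=\cc\,\Theta$. This proves \eqref{wave}, and with it the Front Theorem.\qed

\subsection{Domain of dependence}
\begin{lemma}\label{local}
Let $(\NN,a)$ and $(\NN',a')$ be $j$-waves given by the Front Theorem for two metrics $g$ and $g'$. Assume that $g=g'$ on the past side $P_i$ of an $i$-front, $i\neq j$. Then $\NN\cap P_i=\NN'\cap P_i$, and $a=a'$, $n=n'$ there.
\end{lemma}

\begin{proof}
The difference $w=\phi-\phi'$ is of class $C^1$ and satisfies
$$\pr_tw+V'\cdot\nabla w=\mathcal H\big(g(t,y,\phi),\nabla\phi'\big)-\mathcal H\big(g'(t,y,\phi'),\nabla\phi'\big),$$
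where $V'$ is continuous and close to the flat value of $V$. Follow an integral curve of $\pr_t+V'\cdot\nabla$ backwards on $\NN$, starting from a point of $P_i$. By {\bf T2)} it stays in $P_i$, where $g=g'$. The right side is thus $O(\|\pr g'(t)\|_{L^\infty}|w|)$ along the curve. Since $w=0$ at $t=0$, $w$ vanishes on the whole curve. By symmetry the two fronts agree in $P_i$. There the amplitudes solve the same differential equation along the generators, with the same initial value.
\end{proof}

\section{Proof of the Cell Theorem}\label{se:cell}

\subsection{Extension of the data}
\begin{lemma}\label{extension}
After decreasing $\si$, there is a metric $G$ with $\|G-\mm\|_{H^{5/2+\si}(\R^{1+3})}\les\ep$ such that $G=\gamma$ and $\pr G=\Psi$ on $\Sigma$, and $\RR(G)=0$ on $\Sigma\cap\{t\le T+\frac12\}$.
\end{lemma}

\begin{proof}
Let $\Xi=1_{\{F=0\}}(Q(\gamma,\Psi)-\DD\Psi)/\gamma^{00}$, which is $O(\ep)$ in $H^\si$. By \eqref{almostnull}, $\gamma^{nn}=0$ where $0<F\le T+\frac12$. In view of \eqref{jet} and \eqref{boxtrace}, it is enough to find $G$ such that $(G,\pr_tG,\pr_t^2G)=(\gamma,\pi,\Xi)$ on $\Sigma$, where $\pi=\Psi_0$.

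For dyadic $\la\ge1$, let the subscript $\la$ denote smooth truncation to frequencies $\les\la$. Put $s=t-F_\la(x)$ and $G^\la=\gamma_\la+s\pi_\la+\frac12s^2\Xi_\la$. With the notation $v^\flat=v_{2\la}-v_\la$ we have $G^{2\la}-G^\la=b_0+b_1s+b_2s^2$, where
$$b_0=\gamma^\flat-\pi_{2\la}F^\flat+\tfrac12\Xi_{2\la}(F^\flat)^2,\qquad b_1=\pi^\flat-\Xi_{2\la}F^\flat,\qquad b_2=\tfrac12\Xi^\flat .$$
We claim that
\begin{equation}\label{bm}
\|b_m\|_{L^2}\les\ep\la^{m-2-\si}.
\end{equation}

Write $v^\flat=\la^{-1}R^k*\pr_kv$, where the $R^k$ are Schwartz kernels of scale $\la^{-1}$ with spectrum in an annulus. Then $|F^\flat|\les\la^{-1}$, and \eqref{tame} gives $\|\Xi_{2\la}F^\flat\|_{L^2}\les\ep\la^{-1-\si}$. This leaves only the first two terms of $b_0$. Since $\pr_k\gamma=\Psi_k+\pi\,\pr_kF$,
\begin{multline*}
\la(\gamma^\flat-\pi_{2\la}F^\flat)=R^k*\Psi_k+\pr_kF\,(R^k*\pi)\\
+(\pi-\pi_{2\la})\,R^k*\pr_kF+\int R^k(\xi)\,\Delta_{-\xi}\pi\,\Delta_{-\xi}\pr_kF\,d\xi .
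\end{multline*}
Each term is $O(\ep\la^{-1-\si})$ in $L^2$, the last two by \eqref{tame}. This proves \eqref{bm}.

We have $|F_\la-F|\le C/\la$. Choose $\zeta\in C_0^\infty(\R)$ equal to $1$ on $[-2C,2C]$, and set
$$G=\mm+\zeta(t-F_1)(G^1-\mm)+\sum_\la\zeta\big(\la(t-F_\la)\big)(G^{2\la}-G^\la).$$
By \eqref{bm} and Bernstein's inequality, the $\la$-th term has $H^l(\R^{1+3})$ norm $O(\ep\la^{l-5/2-\si})$ for $0\le l\le3$. The series therefore converges in $H^{5/2+\si/2}$. Near $\Sigma$ each partial sum is one of the $G^\la$, so $G$ has the required traces. A spatial cutoff makes $G-\mm$ compactly supported.
\end{proof}

We now keep $\si$ fixed. The Sobolev embeddings give $G\in C^{1/2}$, and
\begin{equation}\label{Gtraces}
\|\pr^2G\|_{L^\infty_tH^\si_x}+\|\pr^{\le2}(G-\mm)\|_{L^2_xC^\si_t}+\|\pr G\|_{L^4_xC_t^\si}\les\ep .
\end{equation}

\subsection{Spacelike approximation}
As H\"ormander did for linear equations \cite{Ho}, we replace the characteristic problem by a family of spacelike ones. For small $\de>0$ put $\vartheta=\de^{\si/2}$, $f_{i,\de}=\varrho_\de*f_i$, and
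$$F_\de=\de^2\log\Big(1+\sum_{i\in I}e^{f_{i,\de}/\de^2}\Big),\qquad G_\de=\varrho_\de*G+\vartheta\,dt^2,$$
where $G$ is mollified in all four variables. Then $F_\de>0$ and $|F_\de-F|\les\de$. Let $\Sigma_\de$ be the graph of $F_\de$, $n$ its conormal, and $\Omega=\{t>F_\de\}$. We need three facts, valid for $t\le T+\frac14$.

\medskip\noindent{\bf i.} \emph{On $\Sigma_\de$ we have $G_\de^{nn}\le-c\vartheta$.} Indeed, $n$ is a convex combination of $dt$ and of the covectors $n_i(x')$ with $|x'-x|\le\de$. The index $i$ has weight at most $e^{-1/\de}$ unless $F-f_i\les\de$. In the latter case \eqref{almostnull} gives $G_\de^{-1}(n_i(x'),n_i(x'))\le-c\vartheta+C\de^{1/3}$. The claim follows because $G^{-1}_\de(n,n)$ is convex in the spatial part of $n$.

\medskip\noindent{\bf ii.} \emph{The trace $r_\de$ of $\RR(G_\de)$ on $\Sigma_\de$ satisfies $\|r_\de\|_{L^2}\les\ep\vartheta$.} Indeed, $\RR(G)$ vanishes on $\Sigma$ and is $O(\ep)$ in $L^2_xC^\si_t$. Moreover $\RR(G_\de)-\RR(G)$ is $O(\ep\vartheta)$ in $L^2_xL^\infty_t$, because $\|\varrho_\de*G-G\|_{H^{5/2+\si/2}}\les\ep\de^{\si/2}$.

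\medskip\noindent{\bf iii.} \emph{The function $1_\Omega(t,\cdot)$ is a multiplier on $H^s$, $0\le s\le\frac14$, uniformly in $t$ and $\de$.} Take a basis of vectors $e$ with $e\cdot\omega_i\ne0$ for all $i$. Then $|\pr_ef_{i,\de}|\gtrsim1$ and $|\pr_e^2f_{i,\de}|\les\de^{-1}$, so each $e^{f_{i,\de}/\de^2}$ is convex in the direction $e$. Hence $\{F_\de<t\}$ meets every line parallel to $e$ in an interval.

\medskip
We solve $\RR(g)=0$ in $\Omega$, with $g=G_\de$ and $\pr g=\pr G_\de$ on $\Sigma_\de$. As in \cite{Re}, this reduces to an ordinary Cauchy problem. By {\bf i} and Borel's lemma there is a smooth metric $G^\sharp$, uniformly close to $G_\de$ and with the same Cauchy data on $\Sigma_\de$, such that $\RR(G^\sharp)$ vanishes to infinite order on $\Sigma_\de\cap\{t\le T+\frac18\}$. Let $g$ be the smooth solution of
$$\RR(g)=(1-1_\Omega)\RR(G^\sharp)$$
with the data of $G^\sharp$ at $t=0$. It equals $G^\sharp$ below $\Sigma_\de$. It can be continued as long as it stays close to $\mm$ and $\|\pr g\|_{L^1_tL^\infty_x}$ is finite.

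\subsection{Uniform estimates}
Let $w=1_\Omega(g-G_\de)$. This function is of class $C^{1,1}$, and $\pr^2w=1_\Omega(\pr^2g-\pr^2G_\de)$. For an exponent $\si_2<\si$, to be chosen below, set
$$e(t)=\big\|\big(G_\de+w-\mm-\vartheta\,dt^2,\ \pr_t(G_\de+w)\big)(t)\big\|_{H^{2+\si_2}\times H^{1+\si_2}}.$$
The function $e$ is continuous, and $e(0)\les\ep$. We shall prove that
\begin{equation}\label{boot}
e(t_*)\le\ep^{2/3}\quad\Longrightarrow\quad e(t_*)\les\ep .
\end{equation}

Let $\tilde g$ be the solution on $[0,t_*]$ which Theorem \ref{ST} associates with the data of $G_\de+w$ at time $t_*$. Then
\begin{equation}\label{agree}
\tilde g=g\quad\text{in }\Omega\cap\{t\le t_*\}.
\end{equation}
To see this, let $v=\tilde g-g$. Since $g$ is smooth, we have $|\Box_{\tilde g}v|\le b(t)(|v|+|\pr v|)$ in $\Omega$, with $b\in L^1$. Suppose that $v$ and $\pr v$ vanish on $\Omega\cap\{t\ge t'\}$. By {\bf i} and continuity, $\Sigma_\de$ is spacelike for $\tilde g$ at times slightly before $t'$, and Lemma \ref{energy} shows that $v$ vanishes at those times too. This proves \eqref{agree}.

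We now write $\Box=\Box_{\tilde g}$ and split $\pr g=\psi+\psi'$. Here $\psi'$ solves $\Box\psi'=1_\Omega\Box\pr\tilde g$ with zero data at $t=0$. It vanishes below $\Sigma_\de$ and has zero energy on $\Sigma_\de$. By \eqref{source} and {\bf iii},
\begin{equation}\label{nonlinear}
\|\pr\psi'(t_*)\|_{H^{\si_2}}\les\ep^{4/3}.
\end{equation}
By \eqref{agree}, $\Box\psi=0$ in $\Omega$.

We claim that for every $\la\ge1$ there is a smooth function $\Phi$, supported in a fixed ball, such that
\begin{equation}\label{Phi}
\|\Phi\|_{C^3}\les\ep\la^{C_0},\qquad E(\pr g-\Phi)^{1/2}\les\ep\la^{-\si/4}.
\end{equation}
Here $E$ is the energy on $\Sigma_\de\cap\{t<t_*\}$, and $C_0\ge1$ is an absolute constant. The function $\pr g-\pr G_\de$ vanishes on $\Sigma_\de$. By \eqref{boxtrace}, its time derivative there is $-n\,r_\de/G_\de^{nn}$. Hence {\bf i} and {\bf ii} give $E(\pr g-\pr G_\de)\les\ep^2\vartheta$.

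If $\la\le1/\de$ we take $\Phi=\pr(\varrho_{1/\la}*G)$. The difference $\pr G_\de-\Phi$ and its first derivatives are $O(\ep\la^{-\si/2})$ in $L^2_xL_t^\infty$, and \eqref{Phi} follows. If $\la>1/\de$ we take
$$\Phi=\pr\Big(G_\de-\tfrac12(t-F_\de)^2\,\zeta(F_\de)\,r_\de/G_\de^{nn}\Big),$$
where now $\zeta=1$ on $(-\infty,T]$ and $\zeta=0$ beyond $T+\frac14$. Then $E(\pr g-\Phi)=0$ and $\|\Phi\|_{C^3}\les\ep\de^{-C_0}$. This proves the claim.

Let $v$ solve $\Box v=-1_\Omega\Box\Phi$ with zero data at $t=0$. By {\bf iii}, $\|\pr v(t_*)\|_{H^{1/4}}\les\ep\la^{C_0}$. The function $\psi-\Phi-v$ solves the homogeneous equation in $\Omega$, and its energy on $\Sigma_\de$ is $E(\pr g-\Phi)$. By Lemma \ref{energy}, for every $\la\ge1$,
$$1_\Omega\,\pr\psi(t_*)=O_{H^{1/4}}(\ep\la^{C_0})+O_{L^2}(\ep\la^{-\si/4}).$$
To estimate the Littlewood--Paley piece at frequency $\mu$ we choose $\la=\mu^{1/(8C_0)}$. This shows that $\|1_\Omega\pr\psi(t_*)\|_{H^{\si_2}}\les\ep$ for $\si_2=\si/(64C_0)$. Together with \eqref{nonlinear} and \eqref{Gtraces}, it gives $\|\pr^2w(t_*)\|_{H^{\si_2}}\les\ep$. Since $w$ is supported in a fixed ball, \eqref{boot} follows.

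By continuity $e(t)\les\ep$ as long as $g$ exists. By \eqref{agree} and Theorem \ref{ST}, the continuation criterion is met up to time $T$. The solutions $\tilde g$ corresponding to $t_*=T$ obey the bounds of a rough solution with exponent $\si_2$, uniformly in $\de$.

Along a sequence $\de\to0$ they converge in $C_tH^2_{loc}\cap C^1_tH^1_{loc}$ to a rough solution $g$. Above $\Sigma$ we have $g=G+w$, where $w\in H^2((-\infty,T)\times\R^3)$ vanishes below $\Sigma$. Hence $w$ and $\pr w$ have zero trace on $\Sigma$. The Cell Theorem is proved.\qed

\section{Proof of the Main Theorem}\label{se:main}

\subsection{Induction on the set of waves}
We write $I\setminus i$ for $I\setminus\{i\}$, and put $T_I=N+1-|I|$. We construct, for every $I$, an $I$-solution $g^I$ on $[0,T_I]$ with the following property.

\medskip\noindent{\bf P)} \emph{For each $i\in I$, the $i$-wave of $g^I$ is given by the Front Theorem applied to $g^{I\setminus i}$, and $g^I=g^{I\setminus i}$ on its past side $P_i$.}

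\medskip
For $I=\emptyset$ we use Theorem \ref{ST}, with $F_\emptyset=0$. Assume that the construction is done for all proper subsets of $I$, and define $(\NN_i,a_i)$, $i\in I$, as in {\bf P)}.

\medskip\noindent{\sl Step 1. Consistency.} Fix $i\ne j$ in $I$, and denote by primes the $i$-wave and the $j$-wave constructed in $g^{I\setminus\{i,j\}}$. Thus $\NN_j'$ is a front of $g^{I\setminus i}$, and $g^{I\setminus i}=g^{I\setminus\{i,j\}}$ on $P_j'$. By Lemma \ref{local},
$$\NN_i\cap P_j'=\NN_i'\cap P_j',\qquad \NN_j\cap P_i'=\NN_j'\cap P_i',$$
with equal amplitudes. In particular $P_i\cap P_j'=P_i'\cap P_j'$.

Fix $t$, and a line in the $y$-plane parallel to $\nabla(\phi_i^0-\phi_j^0)$. By {\bf T1)}, both $\phi_i-\phi_j$ and $\phi_i'-\phi_j'$ increase strictly along this line. At the zero of the second function the four fronts coincide. Hence the two functions have the same sign everywhere. In other words, over a given $(t,y)$ the point of $\NN_j$ lies in $P_i$ exactly when the point of $\NN_j'$ lies in $P_i'$. We conclude that
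\begin{equation}\label{consistent}
\NN_j\cap P_i=\NN_j'\cap P_i,\qquad P_j\cap P_i=P_j'\cap P_i=P_j'\cap P_i'.
\end{equation}

Thus, inside $P_i$, the waves $j\neq i$ are those of $g^{I\setminus i}$. Moreover $g^{I\setminus i}=g^{I\setminus j}$ on $P_i\cap P_j$. The metrics $g^{I\setminus i}$ therefore define a single metric $g^-$ on $\bigcup_iP_i$.

\medskip\noindent{\sl Step 2. Data for the last cell.} Let $\Sigma$ be the graph of $F=\max(0,\max_{i\in I}f_i)$. On $\Sigma\cap\{t<T_I+1\}$ we prescribe data as follows. On $\{F=0\}$ we take the metric and the first derivatives given by \eqref{data}. On the face $\{F=f_i\}$ we take
$$\gamma=g^{I\setminus i},\qquad\Psi=\pr g^{I\setminus i}+n_i\otimes a_i .$$
The function $\gamma$ is continuous, and \eqref{jet} holds. By \eqref{consistent}, the interior of this face lies in the last cell of $g^{I\setminus i}$. By the Front Theorem, $\Psi$ is of class $H^{1+\si}$ on it and satisfies \eqref{constraint}.

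We check that the traces of $\Psi$ match along the edges. On the edge between the faces $i$ and $j$, by {\bf S1)} and Step 1, both traces equal
$$\pr g^{I\setminus\{i,j\}}+n_i\otimes a_i+n_j\otimes a_j .$$
Here the Sobolev traces are pointwise values for almost every $t$, because $H^{1+\si}_{t,y}\subset L^2_tC^0_y$.

Consider next the edge between the face $i$ and $\{F=0\}$. Both lie in the graph \eqref{lid} formed with the last cell of $g^{I\setminus i}$ and with $\NN_i$. By the Trace Lemma, $\pr g^{I\setminus i}$ has matching traces along this edge. The added term $n_i\otimes a_i$ equals $n_i\otimes\pi_i$ there, which is the jump of the data \eqref{data}.

By {\bf T1)} and {\bf T3)}, three pieces meet only along curves. Hence the gradient of $\Psi$ has no singular part, and $\Psi$ is $O(\ep)$ in $H^{1+\si}$.

To verify \eqref{almostnull}, suppose first that $f_i(x)\ge0$. Then $n_i(x)$ is null for $g^-$ at $(f_i(x),x)$, and $g^-$ is of class $C^{1/2}$ on the segment from this point to $(F(x),x)$. If $f_i(x)<0$, we compare instead with a point of $\Pi_i$ at distance $O(|f_i(x)|)$ from $x$, and use that $n_i\in C^{1/3}$.

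Finally, choose $\zeta(t)$ equal to $1$ for $t\le T_I+\frac12$ and to $0$ for $t\ge T_I+\frac34$. We replace $(\gamma-\mm,\Psi)$ by $\big(\zeta(\gamma-\mm),\ \zeta\Psi+d\zeta\otimes(\gamma-\mm)\big)$. All the hypotheses of the Cell Theorem now hold.

\medskip\noindent{\sl Step 3. Gluing.} The Cell Theorem gives a rough solution $g_I$ on $[0,T_I]$. Put $g^I=g_I$ above $\Sigma$, $g^I=g^-$ below $\Sigma$, and $F_I=F$. The conditions {\bf S1)}--{\bf S3)} hold for the last cell and its faces by construction. All other cells and faces lie in the interior of some $P_i$, and inherit these conditions from $g^{I\setminus i}$ by \eqref{consistent}. This completes the induction.

\subsection{The gauge condition}
Let $g=g^I$, with $I=\{1,\dots,N\}$. We show that $\Gamma_\mu=0$ in $C_J\cap\CC$, by induction on $|J|$.

The contracted Bianchi identity holds for the rough solution $g_J$, by mollification. Together with \eqref{ricci} it gives
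$$|\Box_{g_J}\Gamma_\mu|\les|\pr g_J|\sum_\nu|\pr\Gamma_\nu|,$$
so that $\Gamma_\mu(g_J)\in\EE$. For small $\ep$ the cone which bounds $\CC$ is spacelike. Thus $C_J\cap\CC$ is the region between two weakly spacelike graphs. By Lemma \ref{energy}, it suffices to show that $\Gamma_\mu$ has zero energy on the lower one.

On the part of that graph which lies in $\{t=0\}$ we have $\Gamma_\mu=0$ by the choice of the data, and $\pr_t\Gamma_\mu=0$ by the constraint equations, as in \cite{CB}. The rest consists of faces contained in the fronts $\NN_i$, $i\in J$.

Follow a generator of $\NN_i$ backwards from such a face. It stays in $\CC$. By {\bf T2)}, the cells on its past side are of the form $C_{J'}$ with $J'\subset J\setminus i$, and $\Gamma_\mu$ vanishes in these by induction. The jump $b$ of $\Gamma_\mu$ vanishes at $t=0$. By Lemma \ref{polar} it vanishes along almost every such generator. Hence $\Gamma_\mu(g_J)$ has zero trace on the face. Since the face is null, its energy there is zero, and the induction is complete.

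We now have $\RR(g)=0$ and $\Gamma_\mu=0$ in $\CC$. By \eqref{ricci}, $g$ solves \eqref{EVE}.

\subsection{The curvature}
Statements (1) and (2) of the Main Theorem, the jump relation and the bound in $L^p_tL^\infty_x$ all follow from the definition of an $I$-solution. We have
$$R_{\alpha\beta\mu\nu}=\tfrac12\big(\pr_\beta\pr_\mu g_{\alpha\nu}+\pr_\alpha\pr_\nu g_{\beta\mu}-\pr_\alpha\pr_\mu g_{\beta\nu}-\pr_\beta\pr_\nu g_{\alpha\mu}\big)$$
up to terms quadratic in $\pr g$, and
$$\pr^2g=\sum_J1_{C_J}\pr^2g_J+\sum_in_i\otimes n_i\otimes a_i\;\de(t-f_i).$$
The functions $1_{C_J}(t,\cdot)$ are multipliers on $H^\si$, and \eqref{curv} follows.

Finally, contract the $i$-th coefficient in \eqref{curv} with $(\pr_t,e_A,\pr_t,e_B)$, where $e_A=\pr_A+\pr_A\phi_i\,\pr_3$. The result is $-\frac12a_i(e_A,e_B)$. At $t=0$ we have $a_i=-2[k]$, and by \eqref{datajump} the size of this matrix is comparable to $|[k]|$. By \eqref{persist} it remains so along the whole generator. This completes the proof of the Main Theorem.\qed

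\end{document}
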